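\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\M}{\overline{M}}
\newcommand{\Pj}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\dv}{\operatorname{div}}

\newtheoremstyle{stated}{}{}{\itshape}{}{\scshape}{.}{ }{}
\theoremstyle{stated}
\swapnumbers
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Conjecture}[Theorem]{Conjecture}
\newtheoremstyle{upright}{}{}{}{}{\scshape}{.}{ }{}
\theoremstyle{upright}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

\title[Restrictions of extremal divisors]{Effective divisors on $\M_{0,n}$ are restrictions of extremal divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every effective divisor on $\M_{0,n}$ defined over the prime field is the restriction, to a boundary stratum, of a rigid extremal prime divisor on some $\M_{0,N}$. We also give a single sequence of spherical hypertree divisors whose restrictions cut out every such divisor away from the boundary. Thus boundary divisors and degenerations of hypertree divisors generate the effective cone and the Cox ring of $\M_{0,n}$, for every $n$ and in every characteristic.
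\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{intro}

Let $\M_{0,n}$, $n\ge4$, be the moduli space of stable rational curves with $n$ markings, over an algebraically closed field $\Bbbk$ of any characteristic. The complement of the locus $M_{0,n}$ of smooth curves has one component $\delta_I=\delta_{I^c}$ for each partition of the markings into two sets of size at least two. These boundary divisors span the Picard group, but for $n\ge6$ they do not generate the effective cone. Castravet and Tevelev \cite{CT} attached a further extremal divisor to each irreducible hypertree, and proposed the following description.

\begin{Conjecture}\label{conj}
Boundary divisors, together with the forgetful pull-backs of irreducible hypertree divisors, generate the effective cone of $\M_{0,n}$.
\end{Conjecture}

This holds for $n=6$ \cite{HT}, where the same divisors even generate the Cox ring \cite{Ca}. The Cox ring statement for all $n$ is called a ``pipe dream'' in \cite[\S1]{CT}. For $n\ge7$, Opie \cite{O} and Doran, Giansiracusa and Jensen \cite{DGJ} disproved \ref{conj}. The latter also showed that, outside characteristic $2$, sections of extremal classes do not generate the Cox ring. Many more extremal divisors were found by computer in \cite{DJ}. The pseudoeffective cone was shown to be non-polyhedral for $n\ge10$ in \cite{CLTU} and for $n\ge8$ in \cite{Mu}. Finally, Braun \cite{B} constructed infinitely many rigid extremal divisors on $\M_{0,7}$.

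These results leave open what can replace \ref{conj}. A hint appears in \cite[\S4]{O}, where the counterexamples are obtained by restricting a hypertree divisor, that of a bipyramid, to a boundary stratum of a larger moduli space. We determine how much can be obtained by such restrictions. The answer is everything that is defined over the prime field. This condition is necessary, because strata and rigid divisors are defined over that field.

In \S\ref{strata} we fix notation for the embeddings $\xi\colon\M_{0,n}\to\M_{0,N}$ that attach rational tails at the markings. In \S\ref{ht} we construct irreducible spherical hypertrees $\Gamma_m$ on $20m^2+4m+2$ vertices, and prove that \emph{every effective divisor on $M_{0,n}$ defined over the prime field is cut out by $\xi^*D_{\Gamma_m}$, for each large $m$ and a suitable $\xi$} (Theorem \ref{universal}). In particular, all the non-boundary rigid divisors mentioned above are degenerations of this one sequence.

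The restriction of $D_{\Gamma_m}$ may have additional boundary components. To obtain an exact statement, we introduce in \S\ref{new} a new family of rigid extremal divisors, defined by linear relations among cross-ratios. In \S\ref{lifting} we use it to prove our main result: \emph{every effective divisor on $\M_{0,n}$ defined over the prime field equals $\xi^*\Theta$ for a rigid extremal prime divisor $\Theta$ on some $\M_{0,N}$} (Theorem \ref{main}). This is an equality of divisors, with multiplicities and boundary components included. So the classes of restrictions of extremal divisors are exactly the effective classes, ample ones included. Although the Cox ring is not generated by extremal divisors, it is spanned by their restrictions.

The covering curves that prove extremality are constructed in \S\ref{covering}. In \S\ref{size} we show that the hypertrees must be allowed exponentially many vertices, even to reach the divisors with multilinear equations. Our theorems do not classify the extremal rays of a fixed $\M_{0,n}$. They show that the extremal divisors of all these spaces together already contain every effective divisor class.

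\section{Boundary strata and cross-ratios}\label{strata}

Let $V$ be a finite set and $c\colon V\to\{1,\dots,n\}$ a surjection. For each $i$ with $|c^{-1}(i)|\ge2$, fix a stable rational curve marked by $c^{-1}(i)$ and one extra point, with exactly three special points on each component. Glue its extra point to the $i$-th marking. If $|c^{-1}(i)|=1$, just rename the marking. This defines an embedding
$$\xi\colon\M_{0,n}\longrightarrow\M_{0,V}$$
onto a boundary stratum, which we call a {\bf tail map}. A composition of tail maps is a tail map. A boundary divisor of $\M_{0,V}$ either contains the image of $\xi$, or misses it, or is $\delta_{c^{-1}(I)}$ and pulls back to $\delta_I$. For this and other standard facts on the boundary, see \cite{K}.

If an effective divisor $\Theta$ does not contain the image of $\xi$, then $\xi^*\Theta$ is an effective divisor, the {\bf restriction} of $\Theta$. Removing its boundary components gives the {\bf proper transform} of $\Theta$.

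\begin{Lemma}\label{restrict}
Let $s$ be a section of a line bundle on a neighborhood $W$ of the image of $\xi$, with $\xi^*s\neq0$. Let $\Theta$ be an effective divisor without boundary components that agrees with $\dv s$ on $W\cap M_{0,V}$. Then $\xi^*\Theta$ is defined, and $\dv(\xi^*s)-\xi^*\Theta$ is an effective sum of boundary divisors.
\end{Lemma}

\begin{proof}
On $W$ we have $\dv s=\Theta+E$ with $E$ an effective sum of boundary divisors. No component of $\dv s$ contains the image of $\xi$, so we may pull back this equality.
\end{proof}

Write $z_a$ for the position of the marking $a$. For distinct markings $a,b,c$, let $\theta_{abc}$ be the M\"obius function sending $z_a,z_b,z_c$ to $0,1,\infty$. Thus $\theta_{cba}=1/\theta_{abc}$. A {\bf cross-ratio} is a function $\theta_{abc}(z_d)$, with $d$ a fourth marking. It is a unit on $M_{0,n}$ and extends to a morphism $\M_{0,n}\to\Pj^1$. The fibers over $0$, $1$, $\infty$ are the reduced sums of the $\delta_J$ for which $J\cap\{a,b,c,d\}$ is $\{a,d\}$, $\{b,d\}$, $\{c,d\}$, respectively.

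Setting $z_1=0$, $z_2=1$, $z_n=\infty$ makes $M_{0,n}$ an open subset of affine space, whose coordinates $z_3,\dots,z_{n-1}$ are cross-ratios. An effective divisor on $M_{0,n}$ defined over the prime field is cut out by a polynomial with integer coefficients. We regard such a polynomial as a sum of monomials with coefficients $\pm1$, repetitions allowed. Each of these signed monomials is a nonempty product of cross-ratios, because for any cross-ratio $\lambda$ we have
\begin{equation}\label{signs}
1=\lambda\cdot\frac1\lambda,\qquad -1=\lambda\cdot\frac1{1-\lambda}\cdot\frac{\lambda-1}{\lambda}.
\end{equation}

\section{Equations of spherical hypertree divisors}\label{ht}

We recall what we need from \cite{CT}. The black triangles of a bicolored triangulation of the sphere form a hypertree $\Gamma$, consisting of $|V|-2$ triples in the vertex set $V$. It is irreducible unless the triangulation is a connected sum \cite[1.6]{CT}. An irreducible hypertree determines an extremal prime divisor $D_\Gamma\subset\M_{0,V}$ meeting the interior \cite[1.5]{CT}.

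To write its equation, represent the markings by vectors $p_v\in\Bbbk^2$ and put $[ab]=\det(p_a,p_b)$. Let $\mathbf A$ be the matrix of the linear system
\begin{equation}\label{system}
[bc]\,y_a+[ca]\,y_b+[ab]\,y_c=0,\qquad \{a,b,c\}\in\Gamma,
\end{equation}
in the unknowns $y_v$. The two coordinates of the $p_v$ give two solutions. Hence the maximal minor of $\mathbf A$ omitting the columns $a,b$ is $\pm[ab]F_\Gamma$, for a multihomogeneous $SL_2$-invariant polynomial $F_\Gamma$ independent of $a,b$. By \cite[\S8]{CT} and \cite[3.1]{O}, $F_\Gamma$ is the equation of $D_\Gamma$ on $M_{0,V}$.

Now let $G$ be a $2$-connected plane graph with at least three vertices. We allow multiple edges but no loops. The vertex set $V$ of its barycentric subdivision consists of the vertices, edges and faces of $G$. Faces of $G$ are bounded by cycles, so the subdivision is simplicial. Each of its $3$-cycles consists of a vertex, an edge and a face that are mutually incident, and so bounds a triangle. Therefore the subdivision is not a connected sum. It is bicolored, with one black triangle $\{v,e,\varphi\}$ for each orientation of each edge $e$, where $v$ is the initial vertex and $\varphi$ is the face on the left. We obtain an irreducible hypertree $\Gamma(G)$.

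Suppose the edges and faces of a plane graph carry labels $x_e$ and $x_\varphi$. Give an oriented edge with $\varphi$ on its left the {\bf weight} $x_e-x_\varphi$. Let $\Lambda$ be the Laplacian: $\Lambda_{vv}$ is the total weight leaving $v$, and $-\Lambda_{vv'}$ is the total weight from $v$ to $v'$. The weight leaving $v$ equals the weight entering $v$, since each is the sum of the edge labels around $v$ minus the sum of the face labels around $v$. So all row sums and column sums of $\Lambda$ vanish.

\begin{Lemma}\label{laplace}
Put $p_v=(1,0)$ for the vertices of $G$, and $p_e=(x_e,1)$, $p_\varphi=(x_\varphi,1)$ for its edges and faces. Then, up to sign, $F_{\Gamma(G)}$ is the determinant of $\Lambda$ with the row and column of any one vertex $v_0$ deleted.
\end{Lemma}

\begin{proof}
Equation \eqref{system} becomes $(x_e-x_\varphi)y_v-y_e+y_\varphi=0$. These equations correspond to the edges of the connected plane graph $G'$ that joins each $e$ to its two faces. The faces of $G'$ correspond to the vertices $v$ of $G$. Going around such a face, add the equations of the oriented edges leaving $v$ and subtract those of the oriented edges entering $v$. The unknowns $y_e,y_\varphi$ cancel, leaving $\sum_{v'}\Lambda_{v'v}y_{v'}=0$.

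The face boundaries with $v\ne v_0$ and the edges of a spanning tree of $G'$ form a basis of the free abelian group on the edges of $G'$. Make the corresponding unimodular row operations on $\mathbf A$, and delete the columns of $v_0$ and of one face $\varphi_0$. The result is block triangular. One diagonal block is the transpose of the reduced Laplacian. The other is the reduced incidence matrix of a tree, which has determinant $\pm1$. Since $[v_0\varphi_0]=1$, the lemma follows.
\end{proof}

The passage from bicolored triangulations to Laplacians goes back to Tutte \cite{T}. We use it to compute arbitrary polynomials, in the spirit of Valiant's universality theorem for determinants \cite{V}.

A {\bf network} is a labeled plane graph with outer face labeled $0$, and with two terminals on that face, $s$ at the bottom and $t$ at the top. Its {\bf value} is the pair $(P,Q)$ of principal minors of $\Lambda$ obtained by deleting $t$, and by deleting both $s$ and $t$. If $Q\ne0$, we can eliminate the non-terminal vertices by taking a Schur complement. Row and column sums remain zero, so the result is
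\begin{equation}\label{schur}
\frac PQ\begin{pmatrix}1&-1\\-1&1\end{pmatrix}.
\end{equation}
We use three constructions.

\begin{enumerate}
\item[i.] \emph{Digon.} Join $s$ to $t$ by a left edge labeled $a$ and a right edge labeled $0$, and label the face between them $b$. The value is $(a-b,1)$.

\item[ii.] \emph{Sum.} Place networks with $Q\ne0$ side by side, identify their bottom terminals and their top terminals, and label the new faces $0$. By \eqref{schur}, the numbers $Q$ multiply and the ratios $P/Q$ add.

\item[iii.] \emph{Inversion with labels $(L,R)$.} Take a network of value $(P,Q)$ with $Q\ne0$, and rename its top terminal $v$. Join $s$ to $v$ by a new edge on the left labeled $L$ and one on the right labeled $R$, and label the two new faces $0$. Join $v$ to a new top terminal $t$ by an edge labeled $0$. Finally, join $s$ to $t$ by an edge on the left labeled $L$ and one on the right labeled $R$. Label the resulting left and right triangular faces $L$ and $R$.
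\end{enumerate}

In (iii), the new edges contribute the total weights
$$s\to v\colon R,\quad v\to s\colon L,\quad v\to t\colon -L,\quad t\to v\colon -R,\quad s\to t\colon L,\quad t\to s\colon R.$$
Put $\beta=P/Q$ and eliminate the old non-terminal vertices. The block of the Laplacian indexed by $s,v$ becomes
$$\begin{pmatrix}\beta+L+R&-\beta-R\\-\beta-L&\beta\end{pmatrix},$$
which has determinant $-LR$. So inversion changes the value by
\begin{equation}\label{inversion}
(P,Q)\longmapsto(-LRQ,\;P).
\end{equation}

For $m\ge2$, let $G_m$ be the unlabeled graph obtained by summing $m$ copies of a digon inverted $2m$ times. It is $2$-connected: inversion only adds ears, and a sum glues $2$-connected graphs along two vertices. It has $m(10m+2)$ edges. By Euler's formula, the hypertree $\Gamma_m=\Gamma(G_m)$ has $20m^2+4m+2$ vertices.

\begin{Theorem}\label{universal}
Let $f\in\Bbbk[z_3,\dots,z_{n-1}]$ be a nonzero sum of fewer than $m$ signed monomials, each of degree at most $m$, where $m\ge n$. Then there is a tail map $\xi$ such that $\xi^*D_{\Gamma_m}$ is defined and equals $\dv f$ on $M_{0,n}$.
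\end{Theorem}

\begin{proof}
All labels will be taken from $z_1=0$, $z_2=1$, $z_3,\dots,z_{n-1}$. A digon can be given either value $(\pm1,1)$. If $P,Q\ne0$, then by \eqref{inversion}, inverting with labels $(1,1)$ and then with labels $(z_j,1)$ takes $(P,Q)$ to $(-z_jP,-Q)$. So each of the $m$ summands of $G_m$ can be labeled to have
$$Q=\pm1,\qquad P/Q=\pm z_{j_1}\cdots z_{j_m},$$
with the sign of $P/Q$ and the indices prescribed, provided that only the last index may equal $1$.

Use one summand for each monomial of $f$, padding with factors $z_2=1$. Give each remaining summand the product $z_3\cdots z_{n-1}\cdot1\cdots1\cdot0$. There is at least one such summand, so every label occurs. The sum has $Q=\pm1$ and $P=\pm f$.

Define $c\colon V\to\{1,\dots,n\}$ by sending the vertices of $G_m$ to $n$, and each edge or face labeled $z_j$ to $j$. Let $\xi$ be a tail map for $c$. Choose three elements of $V$ lying over $1,2,n$. Taking cross-ratios with respect to them defines a morphism $\Psi\colon\M_{0,V}\to(\Pj^1)^V$. On $M_{0,n}$, the composition $\Psi\circ\xi$ is the configuration in \ref{laplace}. Thus $s=\Psi^*F_{\Gamma_m}$ pulls back to $\pm f$ on $M_{0,n}$, and \ref{restrict} applies.
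\end{proof}

\section{Divisors defined by relations among cross-ratios}\label{new}

Fix a set $T$ of at least four markings. A {\bf term} is a pair $(f,\theta)$, where $f$ is a nonzero regular function on $M_{0,T}$, called the coefficient, and $\theta$ is either the constant $1$ or some $\theta_{abc}$ with $a,b,c\in T$.

Given a list of terms $(f_k,\theta_k)$, $1\le k\le r$, a {\bf relation} consists of a subset $S\subset\{1,\dots,r\}$ and a marking $e\in T$, its {\bf center}. We require that $z_e$ is neither a zero nor a pole of $\theta_k$ for $k\in S$, and that
\begin{equation}\label{relation}
\sum_{k\in S}f_k\,\theta_k(z_e)=0\quad\text{on }M_{0,T}.
\end{equation}
The {\bf vector} of the relation has $k$-th entry $\theta_k(z_e)$ if $k\in S$, and $0$ otherwise. We call a list of $r\ge2$ terms {\bf determined} if some $f_k$ is a unit, and there are $r-1$ relations whose vectors are linearly independent over $\Bbbk(M_{0,T})$.

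For each $k$, introduce five new markings $y_k,w_k,w_k^0,w_k^1,w_k^\infty$. We use the same letters for their positions. Put $N=|T|+5r$, and let $\rho\colon\M_{0,N}\to\M_{0,T}$ forget the new markings. Let $\chi_k$ be the image of $w_k$ under the M\"obius function sending $w_k^0,w_k^1,w_k^\infty$ to $0,1,\infty$. Define
\begin{equation}\label{Phi}
t_k=\chi_k\,\theta_k(y_k),\qquad \Phi=\sum_{k=1}^r f_kt_k,
\end{equation}
and let $\Theta\subset\M_{0,N}$ be the closure of the divisor of $\Phi$ on $M_{0,N}$.

\begin{Lemma}\label{prime}
For a determined list, $\Theta$ is a rational prime divisor.
\end{Lemma}

\begin{proof}
We may use $t_k$ as a coordinate in place of $w_k$. Then $M_{0,N}$ is open in $Y\times\mathbb A^r$, where the rational variety $Y$ parameterizes all markings except the $w_k$. Since some $f_k$ is a unit, $\Phi=0$ is the graph of a regular function on $Y\times\mathbb A^{r-1}$. Since $r\ge2$ and no $f_k$ is zero, a general point of this graph has $\chi_k\ne0,1$ for all $k$. Moving each quadruple $w_k,w_k^0,w_k^1,w_k^\infty$ by a general M\"obius transformation preserves $\Phi$ and makes all markings distinct. So the graph meets $M_{0,N}$.
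\end{proof}

\begin{Theorem}\label{extremal}
For a determined list, $\Theta$ spans an extremal ray of the pseudoeffective cone of $\M_{0,N}$. It is also rigid: $h^0(j\Theta)=1$ for all $j\ge1$.
\end{Theorem}

We prove this in \S\ref{covering}, after giving the application.

\begin{Example}
Take a hyperplane $\sum f_kt_k=0$ in $\Bbbk^r$, $r\ge2$, that is spanned by vectors with entries $0$ and $1$, and has no zero coefficient. The list of terms $(f_k,1)$ is determined, so $\sum f_k\chi_k=0$ is rigid and extremal. For $r=2$ this is the locus $\chi_1=\chi_2$ where two quadruples have the same cross-ratio.
\end{Example}

\section{Lifting effective divisors to extremal divisors}\label{lifting}

\begin{Theorem}\label{main}
Let $D$ be an effective divisor on $\M_{0,n}$ defined over the prime field. There are a tail map $\xi\colon\M_{0,n}\to\M_{0,N}$ and a rigid prime divisor $\Theta\subset\M_{0,N}$, spanning an extremal ray of the pseudoeffective cone and not containing the image of $\xi$, such that $\xi^*\Theta=D$.
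\end{Theorem}

We first record what \ref{universal} and \ref{main} give in place of \ref{conj}.

\begin{Corollary}\label{generation}
The following hold for every $n\ge4$ and in every characteristic.
\begin{enumerate}
\item A class in $\operatorname{Pic}(\M_{0,n})$ is effective if and only if it is the class of the restriction of a rigid extremal prime divisor under a tail map. The sections defining these restrictions span the Cox ring.
\item The Cox ring and the effective cone of $\M_{0,n}$ are generated by the boundary divisors and the proper transforms of the $D_{\Gamma_m}$ under tail maps.
\item Every rigid prime divisor meeting $M_{0,n}$ is a proper transform of $D_{\Gamma_m}$, for all large $m$.
\end{enumerate}
\end{Corollary}

\begin{proof}
The space $\M_{0,n}$ and its boundary divisors are defined over the prime field, and hence so is every line bundle. By flat base change, every space of sections has a basis defined over that field. Apply \ref{main} and \ref{universal} to the divisors of the basis elements.
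\end{proof}

\begin{proof}[Proof of \ref{main}]
The plan is to make the equation of $D$ the first coefficient of a determined list. As in von Staudt's constructions, the relations record the multiplications and additions that compute this equation. The difficulty is that the intermediate results may have worse poles along the boundary than the equation itself. We remove these poles by doubling the markings.

\emph{Step 1: doubling.} Let $T=\{1,1',\dots,n,n'\}$. Let $\iota\colon\M_{0,n}\to\M_{0,T}$ attach a tail carrying $i,i'$ at each marking $i$, and let $\pi$ forget the primed markings. Then $\pi\circ\iota$ is the identity. For $I\subset\{1,\dots,n\}$ put $\tilde I=\{i,i' : i\in I\}$.

Let $U\subset\M_{0,T}$ be the complement of the boundary divisors that miss the image of $\iota$. The boundary divisors of $U$ are the $\delta_{\tilde I}$ with $1\le|I|\le n-1$. On $U$ we have $\pi^*\delta_I=\delta_{\tilde I}$ for every boundary divisor $\delta_I$ of $\M_{0,n}$. For $i\ne j$, the cross-ratio $\tau_{ij}=\theta_{ijj'}(z_{i'})$ is regular on $U$. It vanishes, to order one, exactly on those $\delta_{\tilde I}$ for which $I$ separates $i$ from $j$.

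Choose a polynomial $f$ with integer coefficients cutting out $D$ on $M_{0,n}$. Then $B=D-\dv f$ is an integral combination $\sum b_I\delta_I$ of boundary divisors. Call a rational function $g$ on $\M_{0,T}$ {\bf admissible} if it is a regular section of $\pi^*\cO(B)$ on $U$. The function $f$, pulled back by $\pi$, is admissible. As a section its divisor is $\pi^*D$.

\emph{Step 2: we may assume that $D$ has no boundary component.} Suppose that $\delta_I$ occurs in $D$. Let $\tau_I$ be the product of the $\tau_{ab}$ over all pairs $a<b$ on the same side of the partition $I\,|\,I^c$. Both sides have at least two elements, so $\tau_I$ vanishes on every boundary divisor of $U$ except $\delta_{\tilde I}$. Choose $i\in I$ and $j\notin I$, and put
$$g_I=\tau_{ij}^{-b_I}\,\tau_I^{\,q},\qquad q\gg0.$$
Then $g_I$ is admissible. As a section, it vanishes on every boundary divisor of $U$ other than $\delta_{\tilde I}$, and does not vanish identically on $\delta_{\tilde I}$. In particular it vanishes on the image of $\iota$, which lies in $\delta_{\{1,1'\}}$.

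Consider the section $f+\sum g_I$, summed over the boundary components of $D$. On each boundary divisor of $U$, exactly one summand is not identically zero. So the closure $D'$ of its divisor has no boundary component. It is defined over the prime field, and $\iota^*D'=D$. Since tail maps compose, it suffices to prove the theorem for $D'$. We therefore assume from now on that $D$ has no boundary component, and keep the notation of Step 1.

\emph{Step 3: a determined list with admissible coefficients.} Suppose that a list contains a term $(g,1)$, and let $\lambda=\theta_{abc}(z_d)$ be a cross-ratio on $M_{0,T}$. To \emph{multiply} this term by $\lambda$ means to append two new terms,
$$(-g\lambda,\ \theta_{cba})\qquad\text{and}\qquad(g\lambda,\ 1).$$
They come with two relations, with centers $d$ and $b$:
\begin{equation}\label{multiply}
g+(-g\lambda)\,\theta_{cba}(z_d)=0,\qquad (-g\lambda)\,\theta_{cba}(z_b)+g\lambda=0.
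\end{equation}

Using \eqref{signs}, write $-f=M_1+\dots+M_s$, where each $M_l$ is a nonempty ordered product of cross-ratios. The function $\tau=\prod_{i<j}\tau_{ij}$ vanishes on every boundary divisor of $U$. So we can fix $q\ge1$ such that $\tau^qM$ is admissible whenever $M$ is $1$ or an initial subproduct of some $M_l$.

Begin with the two terms $(f_1,\theta_1)=(f,1)$ and $(f_2,\theta_2)=(\tau^q,1)$. Starting from the first, multiply successively by the factors $\tau_{ij}$ of $\tau^q$, ending at a term $(f\tau^q,1)$. Starting from the second, multiply successively by the factors of $M_l$, ending at a term $(\tau^qM_l,1)$. Do this separately for each $l$. Finally, add the relation
\begin{equation}\label{add}
f\tau^q+\tau^qM_1+\dots+\tau^qM_s=0,
\end{equation}
with any center. We now have $r$ terms and $r-1$ relations. All coefficients are admissible, and $f_2$ is a unit on $M_{0,T}$.

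Let $(g_k)\in\Bbbk(M_{0,T})^r$ be orthogonal to the vectors of these relations. The relations \eqref{multiply} determine each new entry from an earlier one. So $g_k=\alpha f_k$ for the first term and all terms descending from it, and $g_k=\beta f_k$ for the others, for some $\alpha,\beta$. Then \eqref{add} gives $(\alpha-\beta)f\tau^q=0$, so $\alpha=\beta$. Hence the $r-1$ vectors are independent, and the list is determined. By \ref{prime} and \ref{extremal}, its divisor $\Theta$ is prime, rigid and extremal.

\emph{Step 4: the restriction.} Define a tail map $\eta\colon\M_{0,T}\to\M_{0,N}$ as follows. If $\theta_k=\theta_{abc}$, put $y_k$ on the tail at $b$. Put all other new markings on the tail at $1$. Choose this tail to have a node cutting off the pair $\{w_1,w_1^1\}$, and a node cutting off $\{w_k,w_k^0\}$ for each $k\ge2$. Then $\rho\circ\eta$ is the identity, and on the image of $\eta$ we have
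$$\theta_k(y_k)=1\ \text{ for all }k,\qquad \chi_1=1,\qquad \chi_k=0\ \text{ for }k\ge2.$$

Let $\xi=\eta\circ\iota$. Near the image of $\xi$, every $t_k$ is a regular function and every $f_k$ is a regular section of $\rho^*\pi^*\cO(B)$. So $\Phi$ is a regular section of that bundle there. Its pull-back $\xi^*\Phi$ is the section $f$ of $\cO(B)$, whose divisor is $D$. By \ref{restrict}, $D-\xi^*\Theta$ is an effective sum of boundary divisors. But $\xi^*\Theta$ is effective and $D$ has no boundary component, so $\xi^*\Theta=D$.
\end{proof}

\section{Covering curves and extremality}\label{covering}

This section proves \ref{extremal}. The model is a hyperplane through $r$ independent points of $\Pj^r$. Rational normal curves of degree $r-1$ through these points cover it, and they meet its proper transform on the blow-up with degree $-1$. We lift these curves to $\M_{0,N}$ in such a way that boundary divisors take the place of the exceptional divisors.

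\begin{Lemma}\label{curves}
For a general point $x\in\Theta$ there is a morphism $C\colon\Pj^1\to\Theta$ passing through $x$, with $\Theta\cdot C\le-1$. These curves can be chosen in finitely many numerical classes of $\M_{0,N}$.
\end{Lemma}

\begin{proof}
Let $u$ be the coordinate on the source. The markings in $T$ will stay at their positions in $x$. The other markings will be rational functions of $u$, taking their positions in $x$ at $u=\infty$.

\emph{The functions $t_k$.} Let $p_1,\dots,p_{r-1}\in\Bbbk^r$ be the vectors of the relations, evaluated at $\rho(x)$, and let $S_\nu$ and $e_\nu$ be their subsets and centers. Put $p_0=0$ and $S_0=\emptyset$, and choose any $e_0\in T$. The points $p_0,\dots,p_{r-1}$ are an affine basis of the hyperplane $\sum f_kt_k=0$. So $t(x)=\sum\lambda_\nu p_\nu$, where the $\lambda_\nu$ are general subject to $\sum\lambda_\nu=1$. With distinct $u_0,\dots,u_{r-1}\in\Bbbk$ fixed in advance, put
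$$Q(u)=\sum_\nu\lambda_\nu\prod_{\mu\ne\nu}(u-u_\mu),\qquad P_k(u)=\sum_\nu\lambda_\nu p_{\nu k}\prod_{\mu\ne\nu}(u-u_\mu),$$
and $t_k(u)=P_k(u)/Q(u)$. This curve lies in the hyperplane, with $t(u_\nu)=p_\nu$ and $t(\infty)=t(x)$.

The polynomial $Q$ is a general monic polynomial of degree $r-1$, so its roots are distinct and differ from the $u_\nu$. Each $P_k$ is nonzero, because the hyperplane is not $t_k=0$. Moreover $P_k$ is prime to $Q$. Indeed, this condition is unchanged by scaling $\lambda$, and varying $\lambda_0$ alone fixes $P_k$ while moving $Q$ in a pencil without base points.

\emph{The functions $y_k$ and $\chi_k$.} If $\theta_k=1$, keep $y_k$ constant and put $h_k=1$, $d_k=0$. Otherwise put $d_k=r+2$, and choose a rational function $h_k(u)$ of degree $d_k$ such that:
\begin{itemize}
\item $h_k(\infty)$ is the value of $\theta_k(y_k)$ at $x$;
\item $h_k(u_\nu)=p_{\nu k}$ if $k\in S_\nu$, and $h_k(u_\nu)=1$ otherwise;
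\item its zeros and poles are simple, and avoid the roots of $QP_k$ and the zeros and poles of the other $h_l$.
\end{itemize}
To find $h_k$, take a general monic denominator of degree $r+2$. The numerators satisfying the first two conditions have the form $R(u)+(\alpha u+\beta)\prod(u-u_\nu)$, with $R$ fixed and nonzero at the $u_\nu$. A root at any other given point is one condition on $(\alpha,\beta)$, and a double root is two. So a general choice works.

Define $y_k(u)$ by $\theta_k(y_k)=h_k$ when $\theta_k\ne1$. For all $k$ put $\chi_k=t_k/h_k$, so that $\deg\chi_k\le r-1+d_k$.

\emph{The quadruples.} We single out the following distinct values of $u$. To each we assign a center in $T$ and a set of active indices.
\begin{enumerate}
\item[(a)] The $r$ values $u_\nu$. The center is $e_\nu$ and all indices are active. For $k\notin S_\nu$ we have $\chi_k=0$. For $k\in S_\nu$ we have $\chi_k=1$, and $y_k$ is at the center if $\theta_k\ne1$.
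\item[(b)] The $r-1$ roots of $Q$. The center is arbitrary and all indices are active. Here $\chi_k=\infty$ for all $k$.
\item[(c)] For each $k$, the $2d_k$ zeros and poles of $h_k$. Only $k$ is active. The center is the zero or the pole of $\theta_k$, respectively, so $y_k$ is at the center. Here $\chi_k=\infty$ or $\chi_k=0$, respectively.
\end{enumerate}

Choose $w_k^0,w_k^1,w_k^\infty$ by interpolation. Besides the condition at $u=\infty$, we impose the following at each special value where $k$ is active: the three points are distinct, and the one whose superscript is the value of $\chi_k$ is at the center. These three functions and $\chi_k(u)$ determine $w_k(u)$, which is then also at the center at these values. We obtain a morphism $C\colon\Pj^1\to\M_{0,N}$ with $C(\infty)=x$. Since $\Phi$ vanishes along it, the image lies in $\Theta$.

At a special value, let $J$ be the set of markings located at the center. It contains exactly one element of $T$, and $C$ passes through $\delta_J$ at this value. For active $k$, the set $J$ contains $w_k$ and exactly one of $w_k^0,w_k^1,w_k^\infty$. Therefore $\chi_k$ takes the value listed above on all of $\delta_J$.

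\emph{The intersection number.} Write the morphisms $\chi_k$ and $\theta_k(y_k)$ to $\Pj^1$ as ratios $\alpha_k/\beta_k$ and $\alpha_k'/\beta_k'$ of sections of the pull-backs of $\cO(1)$. If $\theta_k=1$, take $\alpha_k'=\beta_k'=1$. Let $\mathcal L$ be the tensor product of all these line bundles. On $\rho^{-1}(M_{0,T})$, which contains $C$, it has the regular section
$$\sigma=\sum_k f_k\,\alpha_k\alpha_k'\prod_{l\ne k}\beta_l\beta_l'.$$
Its divisor is $\Theta+\sum\mu_J\delta_J$ with all $\mu_J\ge0$. We bound $\mu_J$ for the sets $J$ just found.

In case (a), the summands with $k\notin S_\nu$ vanish on $\delta_J$, because $\alpha_k$ does. The others add up to $\prod_l\beta_l\beta_l'$ times the left side of \eqref{relation}, which is zero. So $\mu_J\ge1$. In case (b), every $\beta_l$ vanishes on $\delta_J$, so $\mu_J\ge r-1$. In case (c), either $\alpha_k'$ and $\beta_k$ vanish on $\delta_J$, or $\alpha_k$ and $\beta_k'$ do. Every summand then vanishes, so $\mu_J\ge1$.

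The curve $C$ lies in no boundary divisor, so any further boundary intersections only lower $\Theta\cdot C$. Since $\mathcal L\cdot C\le\sum_k(r-1+2d_k)$, we get
$$\Theta\cdot C\le\sum_k(r-1+2d_k)-r-(r-1)^2-\sum_k2d_k=-1.$$

Finally, the interpolation can be done with degrees bounded independently of $x$. Then every cross-ratio has bounded degree on $C$. Each boundary divisor lies in a fiber of some cross-ratio, so the non-negative integers $\delta_J\cdot C$ are bounded. They determine the class of $C$.
\end{proof}

\begin{proof}[Proof of \ref{extremal}]
This is the usual covering curve argument; compare \cite[4.1]{CC} and \cite[\S6]{O}. By \ref{curves}, there is a class $\gamma$ with $\Theta\cdot\gamma<0$ whose curves cover a dense subset of $\Theta$. Any other prime divisor fails to contain one of these irreducible curves, and so is non-negative on $\gamma$.

Let $K$ be the closed cone spanned by the other prime divisors. The pseudoeffective cone contains no line, so it equals $\mathbb R_{\ge0}\Theta+K$. Suppose that $\Theta\equiv a\Theta+E$ with $a\ge0$ and $E\in K$. Pairing with $\gamma$ gives $a\ge1$, and the absence of lines then forces $a=1$ and $E\equiv0$. This proves extremality. It also shows that no effective divisor equivalent to $j\Theta$ has a component other than $\Theta$, which is rigidity.
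\end{proof}

\section{The size of a generating set}\label{size}

By \cite{B}, no finite set of divisors generates the effective cone when $n\ge7$. We close by showing that any generating set must be very large even for a restricted finite collection of classes.

Put $\nu=n-1$, and place the last marking at infinity and the others at $x_1,\dots,x_\nu$. A nonzero translation-invariant form $F(x_1,\dots,x_\nu)$ of degree $d$ defines a hypersurface in Kapranov's $\Pj^{n-3}$. Its proper transform has class
$$dH-\sum_{3\le|I|<\nu}m_I\delta_I,$$
where $H$ is the hyperplane class, $I\subset\{1,\dots,\nu\}$, and $m_I$ is the multiplicity of $F$ along the diagonal where the $x_i$, $i\in I$, coincide. Every prime divisor other than these $\delta_I$ arises in this way; see \cite[\S2]{O} and \cite{DGJ}. Call the divisor {\bf multilinear} if all monomials of $F$ are squarefree.

\begin{Proposition}\label{many}
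There is $c>0$ such that, for large $n$, any set of prime divisors whose cone contains the classes of all multilinear divisors has at least $\exp(\exp(cn))$ elements.
\end{Proposition}

\begin{proof}
Let $F$ be any form as above. At the point of $\{0,1\}^\nu$ with support $I$, the diagonals of $I$ and $I^c$ meet transversally, so $F$ has multiplicity at least $m_I+m_{I^c}$. By the Schwartz--Zippel lemma with multiplicities \cite{DKSS}, the multiplicities of $F$ on $\{0,1\}^\nu$ add up to at most $2^{\nu-1}d$. Thus the average of $m_I$ over all subsets is at most $d/4$. Almost all subsets satisfy $0.45\nu\le|I|<\nu$, so for large $n$ the average over these is at most $0.3d$.

Put $d_0=\lfloor\nu/3\rfloor$ and $b=\lfloor e^{d_0/50}/3\rfloor$. Draw such subsets $I_1,\dots,I_b$ independently and uniformly, and consider the linear function on divisor classes
$$\ell=0.35\,d-\frac1b\sum_j m_{I_j}.$$
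It is non-negative on the $\delta_I$ above. For any other given prime divisor we have $0\le m_I\le d$, so Hoeffding's inequality \cite{H} shows that $\ell<0$ with probability at most $e^{-b/200}$. Hence, given fewer than $e^{b/200}$ prime divisors, we can choose the $I_j$ so that $\ell\ge0$ on all of them.

On the other hand, the products of $d_0$ differences $x_i-x_j$ in disjoint pairs of variables span a Specht module, of dimension
$$\binom\nu{d_0}-\binom\nu{d_0-1}\ge\frac12\binom\nu{d_0}.$$
By Hoeffding's inequality for sampling without replacement, at most a fraction $e^{-d_0/50}$ of the squarefree monomials of degree $d_0$ have at most $0.35d_0$ variables in a given $I_j$. For all $j$ together, this excludes at most a third of the monomials. So some nonzero $F$ in the module involves none of them. It vanishes to order greater than $0.35d_0$ where $x_i=0$ for all $i\in I_j$. By translation invariance, $m_{I_j}>0.35d_0$ for every $j$. Thus $\ell<0$ on a multilinear divisor.
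\end{proof}

There are only $\exp(O(N\log N))$ hypertrees and tail maps with at most $N$ markings. So \ref{many} shows that proper transforms of hypertree divisors, together with the boundary, cannot generate all multilinear classes unless the number of vertices is allowed to be exponential in $n$.

\begin{Remark}
Theorem \ref{universal} uses hypertree divisors but allows extra boundary components, while Theorem \ref{main} is exact but uses the divisors of \S\ref{new}. We do not know whether, in characteristic zero, the divisor $\Theta$ in \ref{main} can always be taken to be a hypertree divisor.
\end{Remark}

\end{document}
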